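\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,chngcntr}
\usepackage[colorlinks=true]{hyperref}
\renewcommand{\thesection}{\Alph{section}}
\counterwithout{subsection}{section}
\counterwithin{equation}{subsection}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\shO}{\mathscr{O}}
\newcommand{\Dmod}{\mathscr{D}}
\newcommand{\mexp}{\widetilde{\alpha}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}

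\begin{document}

\title{K-stability of Fano hypersurfaces with large minimal exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Fano hypersurface of degree $d\geq 3$ in $\PP^{n-1}$ is K-semistable if its minimal exponent is at least $n/d$, and K-stable if the inequality is strict. There is no restriction on the dimension, the index, or the singular locus, and the bound for K-stability is sharp for all $n$ and $d$. The proof uses the restriction theorems for minimal exponents and for multiplier ideals. As an application, all nodal Fano hypersurfaces of degree at least three are K-stable.
\end{abstract}

\maketitle

\section{Introduction}

Let $X\subseteq\PP^{n-1}$ be a complex hypersurface of degree $d$, with $3\leq d<n$. Its \emph{minimal exponent} $\mexp(X)$, introduced by Saito \cite{Sai93}, refines the log-canonical threshold. It is infinite exactly when $X$ is smooth, and larger than $1$ exactly when $X$ has rational singularities. In the latter case $X$ is a Fano variety with canonical singularities, of index $n-d$.

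Answering a question of Laza, Park \cite{Par25} proved that $X$ is GIT semistable if $\mexp(X)\geq n/d$, and GIT stable if $\mexp(X)>n/d$. K-stability, which governs K\"ahler--Einstein metrics and the moduli of Fano varieties, is a stronger condition \cite{PT09}: one has to test degenerations that are not hypersurfaces. This raises the question of whether Park's inequalities imply K-stability. We show that they do.

\begin{introtheorem}\label{main}
Let $X\subseteq \PP^{n-1}$ be a hypersurface of degree $d$, with $3\leq d<n$.
\begin{enumerate}
\item If $\mexp(X)\geq n/d$, then $X$ is K-semistable.
\item If $\mexp(X)> n/d$, then $X$ is K-stable.
\end{enumerate}
\end{introtheorem}

For all $n$ and $d$ there is a hypersurface with $\mexp(X)=n/d$ that is not K-stable (see Example~\ref{sharp}).

For cubics of dimension at most four, Theorem~\ref{main} follows from Park's theorem, since K-stability and GIT stability are known to agree \cite{OSS16}, \cite{LX19}, \cite{Liu22}. Certain singular hypersurfaces of index one and large dimension are treated in \cite{LZ21}. Most other work concerns smooth hypersurfaces: those of index one \cite{Fuj19a}, of index two \cite{AZ22}, of index $r\geq 3$ and dimension at least $r^3$ \cite{AZ23}, and general ones \cite{Zhu21}. Theorem~\ref{main} includes all smooth hypersurfaces. We claim no priority for that case; our contribution is the criterion for singular hypersurfaces, with the sharp constant.\\

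\noindent\textbf{Applications.} The hypothesis of Theorem~\ref{main} is local on $X$, so it can be checked for a given type of singularity regardless of the number or position of the singular points.

\begin{introcorollary}\label{applications}
Let $X\subseteq \PP^{n-1}$ be a hypersurface of degree $d$, with $3\leq d<n$. Then $X$ is K-stable, and has a singular K\"ahler--Einstein metric, in each of the following cases.
\begin{enumerate}
\item All singular points of $X$ are ordinary, of multiplicity less than $d$. This includes all nodal hypersurfaces.
\item $X$ has only simple (ADE) singularities, and $\dim X\geq 4$.
\end{enumerate}
\end{introcorollary}

\noindent\textbf{A local inequality.} By the criterion of Fujita and Li, we have to compare the log discrepancy $A(v)$ of a divisorial valuation $v$ with its expected order of vanishing $S(v)$ (see \S\ref{valuations}). We do this in two independent steps. The first one bounds log discrepancies from below in terms of the minimal exponent.

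\begin{introtheorem}\label{local}
Let $U\subseteq\Af^n$ be an affine open set, and $D\subseteq U$ the hypersurface defined by $f\in\shO(U)$, with $\mexp(f)\geq\alpha$ for a real number $\alpha>1$. Let $g_1,\ldots,g_r\in\shO(U)$ be nonzero, and let $a_1,\ldots,a_r,\theta$ be rational numbers with $0<a_j<\theta$. Suppose that every valuation $w$ over $U$ such that $w(g_j)\geq a_j$ for all $j$ satisfies $w(f)\geq\theta$. Then every valuation $v$ over $D$ such that $v(g_j)\geq a_j$ for all $j$ satisfies
$$A(v)\geq(\alpha-1)\theta.$$
If equality holds, there is a valuation $w$ over $U$ with $w(g_j)\geq a_j$ for all $j$, and $A(w)\leq A(v)+\theta$. It can be chosen to be monomial on any given log-resolution of $fg_1\cdots g_r$.
\end{introtheorem}

\noindent\textbf{Forms of low degree.} On the affine cone over $X$, the condition $a_j<\theta$ can be arranged when the $g_j$ are forms of degree less than $d$. A valuation is in general not determined by its values on these forms. The second step bounds the information that is lost.

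\begin{introtheorem}\label{lowdegree}
Let $w$ be a homogeneous valuation over $\Af^n$, and $k\geq1$. Let $u$ be a valuation over $\Af^n$ such that $u(g)\geq w(g)$ for all forms $g$ of degree $k$. Then every form $h$ satisfies
$$u(h)\geq w(h)-\frac{\deg h}{k}\big(A(w)-nS(w)\big).$$
\end{introtheorem}

With $k=d-1$, this shows that Theorem~\ref{local} applies with $\theta=\frac{d}{d-1}\big((n-1)S(v)-A(v)\big)$. For $\alpha=n/d$, its conclusion is exactly the inequality $A(v)\geq(n-d)S(v)$ required for K-semistability. K-stability follows from an analysis of the case of equality.

\section{Preliminaries}

\subsection{Minimal exponents}
Let $f$ be a nonzero regular function on a smooth variety, defining a nonempty hypersurface. Its Bernstein--Sato polynomial factors as $b_f(s)=(s+1)\widetilde b_f(s)$, and $\mexp(f)$ is the negative of the largest root of $\widetilde b_f$. It is the minimum of the local invariants $\mexp_x(f)$, which depend only on the hypersurface and are preserved by smooth pullback. The restriction theorem \cite[Theorem~E(1)]{MP20} says that if $H$ is a smooth hypersurface on which $f$ is not identically zero, and $x\in H$ is a zero of $f$, then
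\begin{equation}\label{restriction}
\mexp_x(f)\geq\mexp_x(f|_H).
\end{equation}

From now on we write $R=\CC[x_1,\ldots,x_n]$, and $R_m$ for the forms of degree $m$. The following is part of the cone formula in \cite{Par25}. We include the short proof.

\begin{lemma}\label{cone}
If $f\in R_d$ defines $X\subseteq\PP^{n-1}$, then $\mexp(f)\geq\min\{\mexp(X),n/d\}$.
\end{lemma}

\begin{proof}
Suppose that $\beta=\mexp(f)<\mexp(X)$. The polynomial $\widetilde b_f$ is the minimal polynomial of $s$ on $\mathcal M=(s+1)\big(\Dmod[s]f^s/\Dmod[s]f^{s+1}\big)$. Hence $\mathcal M/(s+\beta)\mathcal M$ is nonzero and supported at the origin. It is generated by the class of $(s+1)f^s$, on which $\sum\partial_ix_i$ acts by $n-d\beta$. By Kashiwara's equivalence, the eigenvalues of this operator on a module supported at the origin are nonpositive. Therefore $\beta\geq n/d$.
\end{proof}

\subsection{Valuations and K-stability}\label{valuations}
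A \emph{valuation over} a normal Gorenstein variety $Y$ will always mean $w=c\cdot\ord_E$, where $E$ is a prime divisor over $Y$ and $c\in\QQ_{>0}$. Its log discrepancy is $A(w)=c\cdot A_Y(E)$. A valuation over a hypersurface is evaluated on functions of the ambient variety by restriction, and its log discrepancy is computed on the hypersurface. A basis $(g_j)$ of a finite-dimensional space of functions is \emph{adapted} to $w$ if $w(\sum c_jg_j)=\min\{w(g_j):c_j\neq0\}$ for all constants $c_j$.

Let $Y$ be either $\PP^{n-1}$, or a hypersurface $X$ of degree $d<n$ with canonical singularities. Let $\iota$ be its index, that is, $n$ or $n-d$. A valuation $w$ over the affine cone is \emph{homogeneous} if it is $\CC^*$-invariant. On forms it is then given by
$$w(g)=w_0(g)+c\deg g,$$
where $c\geq0$ and $w_0$ is either zero or a valuation over $Y$. Let $S_m(w)$ be $1/m$ times the average value of $w$ on an adapted basis of $H^0(Y,\shO(m))$. The limit $S(w)=\lim S_m(w)$ exists (see \cite{BJ20}), and
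\begin{equation}\label{shift}
A(w)=A(w_0)+\iota c,\qquad S(w)=S(w_0)+c.
\end{equation}

A prime divisor $E$ over $X$ is \emph{dreamy} if the algebra
$$\bigoplus_{m,j\geq0}\{g\in H^0(X,\shO(m)):\ord_E(g)\geq j\}$$
is finitely generated. We use the valuative criterion in the form given in \cite{Fuj19b} (see also \cite{Li17}): $X$ is K-semistable if and only if
\begin{equation}\label{criterion}
A(\ord_E)\geq(n-d)S(\ord_E)
\end{equation}
for every dreamy $E$, and it is K-stable if and only if the inequality is strict for every dreamy $E$.

\subsection{Extending valuations from a hypersurface}\label{extension}
Let $D=\{f=0\}$ be a normal hypersurface in a smooth affine variety, and $v=c\cdot\ord_E$ a valuation over $D$. Take an embedded log-resolution such that $E$ is a divisor on the strict transform $\widetilde D$. At its generic point, $E$ is the transversal intersection of $\widetilde D$ with a smooth divisor $E'$, which we take to be the exceptional divisor through this point if there is one. By adjunction, $A_D(E)=A(E')-\ord_{E'}(f)$. For rational $s\gg0$, let $w_s$ be the monomial valuation at this point with weight $c$ along $E'$, and weight $s-c\ord_{E'}(f)$ along $\widetilde D$. Then
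\begin{equation}\label{ws}
w_s(f)=s,\qquad A(w_s)=A(v)+s,\qquad w_s(g)\leq v(g)
\end{equation}
for every regular function $g$. If $g|_D\neq0$, then $w_s(g)=v(g)$ for $s\gg0$, and otherwise $w_s(g)\geq s$. If $f$ and $v$ are homogeneous, we make the choices equivariantly, so that $w_s$ is homogeneous.

\begin{lemma}\label{Sws}
Let $v$ be a homogeneous valuation over the cone over $X$, such that $v_0$ is a positive multiple of $\ord_E$ with $E$ dreamy. For $s\gg0$ we have
$$nS(w_s)=(n-1)S(v)+\frac sd.$$
\end{lemma}

\begin{proof}
Lift a finite set of homogeneous generators of the algebra above to $R$, and take $s$ so large that $w_s=v$ on these lifts. Every form $g$ in $\bar R=R/(f)$ then has a lift on which $w_s$ takes the value $v(g)$. Hence $w_s$ induces the filtration given by $js+v$ on
$$f^jR_{m-jd}/f^{j+1}R_{m-(j+1)d}\cong\bar R_{m-jd}.$$
It follows that $mS_m(w_s)$ is the average over $j$ of $js+(m-jd)S_{m-jd}(v)$, with weights $\dim\bar R_{m-jd}$. Since $\dim\bar R_k$ grows like $k^{n-2}$, the average of $m-jd$ is $\frac{n-1}{n}m+o(m)$, and that of $j$ is $\frac{m}{nd}+o(m)$.
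\end{proof}

\section{Local study}

\subsection{Oscillatory integrals}
In this section $U$, $f$, $\alpha$ and the $g_j$ are as in Theorem~\ref{local}. Integrals are taken with respect to Lebesgue measure. We write $\mathbf e(z)=\exp(2\pi i\re z)$, and $\widehat\beta(z)=\int\beta(\tau)\mathbf e(\tau z)\,d\tau$ for $\beta\in C_c^\infty(\CC)$. A function on $\CC$ is \emph{radial} if it depends only on $|z|$.

The first lemma is a consequence of Bernstein's analytic continuation of complex powers \cite{Ber72}.

\begin{lemma}\label{decay}
Let $Y=U\times\Af^m$, let $F\in\shO(Y)$, and let $0<\sigma<\mexp(F)$. Let $\Theta(z,p)$ be a Schwartz function on $\CC\times Y$, supported over a fixed compact subset of $U$. Assume that $\Theta$ is radial in $z$, and that $\int\Theta(z,p)|z|^{2k}\,dz=0$ for all $p$ and all integers $k\geq0$. Then, for $T\geq1$,
$$\left|\int_Y\Theta(TF(p),p)\,dp\right|\leq\|\Theta\|\,T^{-2\sigma},$$
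where $\|\cdot\|$ is a continuous Schwartz seminorm independent of $\Theta$ and $T$.
\end{lemma}

\begin{proof}
After increasing $\sigma$, we may assume that it is not an integer. Iterating the Bernstein--Sato equation gives an algebraic differential operator $P_k(\zeta)$, polynomial in $\zeta$, such that
$$\prod_{i=0}^{k-1}b_F(i-\zeta)\cdot|F|^{-2\zeta}=P_k(\zeta)\big(F^k|F|^{-2\zeta}\big).$$
For $k>2\sigma$, this continues $|F|^{-2\zeta}$ to the half-plane $\re\zeta\leq\sigma$, as a meromorphic family of continuous functionals on our Schwartz functions on $Y$, with polynomial growth in vertical strips. Since $\sigma<\mexp(F)$, the only poles in this half-plane come from the factors $i+1-\zeta$. They are therefore simple, and located at positive integers.

Let $M(\zeta,p)=\frac1\pi\int\Theta(z,p)|z|^{2\zeta-2}\,dz$. This is a meromorphic function of $\zeta$, with values in Schwartz functions on $Y$, which decays rapidly in vertical strips. Its only possible pole with $\re\zeta\geq-1/4$ is at $0$, with residue $\Theta(0,p)$. By hypothesis it vanishes at the positive integers. Mellin inversion gives
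$$\Theta(z,p)=\Theta(0,p)+\frac1{2\pi i}\int_{\re\zeta=-1/4}M(\zeta,p)|z|^{-2\zeta}\,d\zeta.$$
We substitute $z=TF(p)$, integrate over $Y$, and move the contour to $\re\zeta=\sigma$. The residue at $0$ cancels the first term, and the zeros of $M$ cancel the other poles. The integral in the statement is thus equal to
$$\frac1{2\pi i}\int_{\re\zeta=\sigma}T^{-2\zeta}\big\langle|F|^{-2\zeta},M(\zeta,\cdot)\big\rangle\,d\zeta,$$
and the bound follows.
\end{proof}

We show next that the same decay holds for $f$ after cutting off to the region where $|g_j|\leq T^{-b_j}$, as long as $b_j<1$. We encode the cutoffs by auxiliary variables, using the construction $\sum y_jh_j$ by which Musta\c{t}\u{a} \cite{Mus22} relates ideals to hypersurfaces.

\begin{proposition}\label{uniform}
Fix rational numbers $b_1,\ldots,b_r\in(0,1)$, a number $0<\sigma<\alpha$, a radial $\chi\in C_c^\infty(\CC)$, and $\varphi\in C_c^\infty(U)$. There is an integer $N$ such that
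$$\left|\int_U\widehat\beta(Tf)\prod_j\chi(\rho_jT^{b_j}g_j)\,\varphi\right|\leq N\|\beta\|_{C^N}\prod_j(\rho_j+\rho_j^{-1})^N\cdot T^{-2\sigma}$$
for all $T\geq1$, all $\rho_j>0$, and all smooth radial $\beta$ supported in $\{1/2\leq|\tau|\leq2\}$.
\end{proposition}

\begin{proof}
Choose a positive integer $q$ such that all $qb_j$ are integers and $\sigma+1/q<\alpha$. With new variables $t,y_0,\ldots,y_r$, let
$$h_0=t^q,\qquad h_j=t^{q(1-b_j)}g_j,\qquad F=f+\sum_{j=0}^ry_jh_j.$$
The function $F$ is smooth where $t\neq0$, and its restriction to $\{t=0\}$ is $f$. Hence $\mexp(F)\geq\alpha$ by (\ref{restriction}).

Fix a nonzero radial function $\chi_0\geq0$ in $C_c^\infty(\CC^*)$, and define $\Psi\in C_c^\infty(\CC^{r+1})$ by
$$\Psi(z_0,\ldots,z_r)=\chi_0(z_0)\prod_{j=1}^r\chi\big(\rho_jz_j/|z_0|^{1-b_j}\big).$$
Write $\Psi(z)=\int\Phi(y)\mathbf e(y\cdot z)\,dy$. The Schwartz function $\Phi$ is invariant under rotation of each variable, and each of its seminorms is bounded by a polynomial in the $\rho_j^{\pm1}$. After the change of variables $y\mapsto\tau y$, we obtain
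$$\widehat\beta(Tf)\,\Psi(Th_0,\ldots,Th_r)=\int\Theta(TF,y)\,dy,$$
where
$$\Theta(z,y)=\int\beta(\tau)|\tau|^{2r+2}\Phi(\tau y)\,\mathbf e(\tau z)\,d\tau.$$
This function is Schwartz and radial in $z$. Its moments in $z$ vanish, because $\beta$ is zero near the origin.

On the other hand,
$$\Psi(Th_0,\ldots,Th_r)=\chi_0(Tt^q)\prod_j\chi(\rho_jT^{b_j}g_j),$$
and $\int\chi_0(Tt^q)\,dt$ is a positive constant times $T^{-2/q}$. Let $\varphi_0\in C_c^\infty(\CC)$ be equal to $1$ on the support of $\chi_0(Tt^q)$ for all $T\geq1$. The result follows from Lemma~\ref{decay}, applied to $\Theta(z,y)\varphi(x)\varphi_0(t)$ with the exponent $\sigma+1/q$.
\end{proof}

\subsection{Volumes and log discrepancies}
Let $a_1,\ldots,a_r$ and $v$ be as in Theorem~\ref{local}. For $s>0$, define
$$\lambda(s)=\inf\{A(w):w(f)\geq s\text{ and }w(g_j)\geq a_j\text{ for all }j\},$$
where $w$ runs over the valuations over $U$. The valuations $w_s$ of \S\ref{extension} show that
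\begin{equation}\label{large}
\lambda(s)\leq A(v)+s\quad\text{for }s\gg0.
\end{equation}

To compute $\lambda(s)$, it is enough to use monomial valuations on a log-resolution of $fg_1\cdots g_r$. Each stratum gives a linear program with rational coefficients. Hence $\lambda$ is continuous and piecewise linear, with finitely many break points, all rational, and the infimum is attained for rational $s$. Changing variables to the resolution gives the usual asymptotic formula
\begin{equation}\label{volume}
\vol\{x\in B:|f|\leq\varepsilon^s\text{ and }|g_j|\leq c\,\varepsilon^{a_j}\text{ for all }j\}=\varepsilon^{2\lambda(s)+o(1)}
\end{equation}
as $\varepsilon\to0$. Here $c>0$ is any constant, and $B\subseteq U$ is any compact set whose interior meets the image of every stratum.

\begin{proposition}\label{slope}
If $s>\max a_j$ and $\lambda(s)<\alpha s$, then the left derivative of $\lambda$ at $s$ is at least $1$.
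\end{proposition}

\begin{proof}
Since the break points are rational and the hypotheses are open conditions, we may assume that $s$ is rational. Choose $\sigma<\alpha$ with $\lambda(s)<\sigma s$. Let $\chi\geq0$ be smooth and radial, equal to $1$ for $|z|\leq1$ and to $0$ for $|z|\geq2$. Let $\varphi\geq0$ in $C_c^\infty(U)$ be equal to $1$ on a set $B$ as above. Finally, let $\psi\in C_c^\infty(\CC)$ be radial, with $\widehat\psi\geq0$ everywhere and $\widehat\psi\geq1$ on the unit disc. Put $\varphi_\varepsilon=\varphi\prod_j\chi(g_j/\varepsilon^{a_j})$. By (\ref{volume}),
$$I(\varepsilon):=\int_U\widehat\psi(f/\varepsilon^s)\,\varphi_\varepsilon\geq\varepsilon^{2\lambda(s)+o(1)}.$$

Fix $0<s'<s$. In the formula $\widehat\psi(f/\varepsilon^s)=\varepsilon^{2s}\int\psi(\varepsilon^s\tau)\mathbf e(\tau f)\,d\tau$ we insert the partition of unity
$$1=\chi(\varepsilon^{s'}\tau)+\sum_T\big(\chi(\tau/T)-\chi(2\tau/T)\big),$$
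where $T$ runs over the numbers $2^i\varepsilon^{-s'}$ with $i\geq1$.

The first term gives $\varepsilon^{2(s-s')}\phi_\varepsilon(f/\varepsilon^{s'})$, where $\phi_\varepsilon$ stays in a bounded set of Schwartz functions. For any $s''<s'$, it is smaller than every power of $\varepsilon$ on $\{|f|>\varepsilon^{s''}\}$. By (\ref{volume}) and the continuity of $\lambda$, its contribution to $I(\varepsilon)$ is at most $\varepsilon^{2(s-s')+2\lambda(s')+o(1)}$.

The term of index $T$ gives $(T\varepsilon^s)^2\,\widehat{\beta_T}(Tf)$, where
$$\beta_T(\tau)=\psi(T\varepsilon^s\tau)\big(\chi(\tau)-\chi(2\tau)\big).$$
It vanishes unless $T\varepsilon^s$ is bounded by a fixed constant. Hence there are $O(|\log\varepsilon|)$ such terms, and the $\beta_T$ are uniformly bounded in every $C^N$-norm. We apply Proposition~\ref{uniform} with $b_j=a_j/s$ and $\rho_j=(T\varepsilon^s)^{-b_j}$. The $\rho_j$ are bounded below, and are at most $\varepsilon^{-(s-s')}$. The total contribution of these terms is therefore at most $\varepsilon^{2\sigma s'-rN(s-s')+o(1)}$, with $N$ independent of $s'$.

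Comparing exponents, we obtain
$$\lambda(s)\geq\min\Big\{\lambda(s')+s-s',\ \sigma s'-\tfrac{rN}2(s-s')\Big\}.$$
For $s'$ close to $s$ the second entry is larger than $\lambda(s)$, so $\lambda(s)\geq\lambda(s')+s-s'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
Let $s_0=\max\{a_1,\ldots,a_r,A(v)/(\alpha-1)\}$. If $s>s_0$ and $\lambda(s)\leq A(v)+s$, then $\lambda(s)<\alpha s$. By Proposition~\ref{slope}, the inequality $\lambda(s)\leq A(v)+s$ then persists slightly to the left of $s$. Starting from (\ref{large}), we conclude that it holds on $[s_0,\infty)$, and that $\lambda$ is strictly increasing on this interval.

By hypothesis, $\lambda$ is constant on $(0,\theta]$. Hence $\theta\leq s_0$. As $\theta>a_j$ for all $j$, this means that $\theta\leq A(v)/(\alpha-1)$. In the case of equality we have $\theta=s_0$, and we take for $w$ a monomial valuation computing $\lambda(\theta)$.
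\end{proof}

\section{Forms of low degree}

\subsection{Monic forms}
Let $\shO=\CC[t]_{(t)}$ and $K=\CC(t)$. A \emph{frame} is a basis $z_1,\ldots,z_n$ of the $\shO$-module $R_1\otimes\shO$. We order the monomials in a frame lexicographically, with $z_n>\cdots>z_1$. A form $P\in R\otimes K$ is \emph{monic of exponent} $a\in\NN^n$ if its leading term is $z^a$, with coefficient $1$. If $a_n=0$, such a form does not involve $z_n$.

Let $Y$ be either $\Af^n$ or a normal cone $C=\{f=0\}\subseteq\Af^n$, and let $w$ be an integer-valued homogeneous valuation over $Y$. Using Laurent expansions, we define
$$\widetilde w\Big(\sum_it^iP_i\Big)=\min_i\{i+w(P_i)\},\qquad P_i\in R.$$
This is a valuation over $Y\times\Af^1$, with log discrepancy $A(w)+1$. Let $p=\dim Y$. Put $J=1$ if $Y=\Af^n$, and $J=\partial f/\partial z_n$ if $Y=C$. Up to a unit, $J$ is the Jacobian of the map $(z_1,\ldots,z_p,t)$ on $Y\times\Af^1$ near $t=0$. We write $\one_p=(1,\ldots,1)\in\NN^p$, and $e_i$ for the standard basis vectors.

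The next lemma uses degeneration to initial terms, as in \cite{dFEM04}.

\begin{lemma}\label{monic}
Assume that $J\neq0$. Let $b\in\NN^p$ and $l\geq1$, and let $P\in K[z_1,\ldots,z_p]$ be monic of exponent $l(b+\one_p)$. Then there is a form $g\in K[z_1,\ldots,z_p]$, monic of exponent $b$, such that
$$\widetilde w(g)\geq\frac1l\widetilde w(P)-A(w)-\widetilde w(J).$$
\end{lemma}

\begin{proof}
Write $a=l(b+\one_p)$. Choose $\mu\geq0$ such that $Q=t^\mu P$ has coefficients in $\shO$. We work on $\Af^p\times B$, with $B$ a small Zariski neighborhood of $t=0$. Choose positive integer weights $\rho_1,\ldots,\rho_p$ that induce the lexicographic order on the monomials of degree at most $|a|$. The polynomial
$$\mathcal Q(z,t,\xi)=\xi^{\rho\cdot a}\,Q(\xi^{-\rho_1}z_1,\ldots,\xi^{-\rho_p}z_p)$$
restricts to $t^\mu z^a$ on $\{\xi=0\}$. Let $c$ be a rational number slightly smaller than $1/l$. The restriction theorem for multiplier ideals \cite[Theorem~9.5.1]{Laz04} gives
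$$t^{\lfloor c\mu\rfloor}z^b\in\mathcal J\big((t^\mu z^a)^c\big)\subseteq\mathcal J(\mathcal Q^c)|_{\xi=0}.$$
The ideal $\mathcal J(\mathcal Q^c)$ is homogeneous for the degree in $z$, and also for the grading in which $z_i$ has weight $\rho_i$ and $\xi$ has weight $1$. Choose a bihomogeneous lift of $t^{\lfloor c\mu\rfloor}z^b$ in this ideal, and set $\xi=1$. Since the family is trivial over $\xi\neq0$, we obtain an element $t^{\lfloor c\mu\rfloor}g\in\mathcal J(Q^c)$, with $g$ monic of exponent $b$.

The restriction of $\widetilde w$ to $K(z_1,\ldots,z_p)$ is a valuation over $\Af^p\times B$. By the ramification formula (see the proof of \cite[Proposition~5.20]{KM98}), its log discrepancy is $A(w)+1+\widetilde w(J)$. The valuative description of multiplier ideals gives
$$\widetilde w(g)>c\,\widetilde w(P)-A(w)-\widetilde w(J)-1.$$
For $c$ close to $1/l$, this is the desired inequality up to an error of at most $2$.

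To remove the error, replace $t$ by $t^q$ in the frame and in $P$, and replace $w$ by $qw$. This multiplies the right-hand side of the desired inequality by $q$. Average the resulting $g$ over the substitutions $t\mapsto\omega t$, with $\omega^q=1$. The average is still monic of exponent $b$, its valuation has not decreased, and it depends only on $t^q$. Hence the original inequality holds up to an error of $2/q$. Since $\widetilde w$ is integer-valued, the lemma follows by taking $q$ large.
\end{proof}

\subsection{The Chebyshev function}
Fix a frame and an integer-valued homogeneous valuation $w$ over $\Af^n$. For $a\in\NN^n$, let
$$\gamma(a)=\max\{\widetilde w(P):P\text{ is monic of exponent }a\}.$$
This is a valuative analogue of the directional Chebyshev constants of Zaharjuta \cite{Zah75} and Witt Nystr\"om \cite{WN14}.

Consider the lattice $\Lambda=\{P\in R_m\otimes K:\widetilde w(P)\geq0\}$. We can compute the length of $\Lambda/(R_m\otimes\shO)$ using either a basis of $R_m$ adapted to $w$, or the flag given by the monomial order. This shows that $\gamma$ is finite, and that
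\begin{equation}\label{length}
\sum_{|a|=m}\gamma(a)=m\,S_m(w)\dim R_m.
\end{equation}

The function $\gamma$ is nonnegative and superadditive. It is also Lipschitz. Indeed, $\gamma(a+e_i)\geq\gamma(a)$. Conversely, if $P$ is monic of exponent $a+e_i$, then $\frac1{a_i+1}\partial P/\partial z_i$ is monic of exponent $a$, and a fixed derivation lowers a divisorial valuation by a bounded amount. It follows that
$$\Gamma(a)=\lim_{l\to\infty}\frac{\gamma(\lfloor la\rfloor)}l$$
is a continuous concave function on $\mathbb R^n_{\geq0}$, homogeneous of degree one, and that $\Gamma\geq\gamma$ on $\NN^n$.

\begin{lemma}\label{jensen}
We have $\Gamma(\one_n)\geq nS(w)$. If equality holds, then $\Gamma$ is linear.
\end{lemma}

\begin{proof}
By (\ref{length}), the average of $\Gamma$ over the simplex $\{|a|=1\}$ is at least $S(w)$. The value of a concave function at the barycenter is at least its average, with equality only if the function is affine.
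\end{proof}

\subsection{Arcs}
An \emph{arc} is a point $x\in\CC[t]^n$, and we write $\ord_x(g)=\ord_tg(x)$. Let $u$ be an integer-valued valuation over $\Af^n$. Given finitely many nonzero polynomials, there is an arc $x$ such that $\ord_x=u$ on all of them. To obtain it, take a general arc transversal to the divisor of $u$, reparametrize it, and truncate it at high order.

Let $w$ be as above. Suppose that $\ord_x\geq w$ on $R_k$; it is enough to check this on an adapted basis. Then $\ord_x\geq\widetilde w$ on $R_k\otimes K$. Let $h$ be a form of degree $e\geq1$ with $h(x)\neq0$. Write $x=t^mx'$ with $x'(0)\neq0$, and put $\nu=\ord_th(x')$, so that
$$\ord_x(h)=em+\nu.$$
Choose a frame with $z_n(x')=1$, and $z_i(x')=0$ for $i<n$.

\begin{proposition}\label{chain}
In this situation, we have $\Gamma(e_n)\geq(w(h)-\nu)/e$, and
$$km\ \geq\ \Gamma(\one_n)+k\Gamma(e_n)-A(w)\ \geq\ nS(w)+\frac ke\big(w(h)-\nu\big)-A(w).$$
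\end{proposition}

\begin{proof}
The form $h/h(x')$ is monic of exponent $e\cdot e_n$, which gives the bound for $\Gamma(e_n)$. Together with Lemma~\ref{jensen}, this proves the second inequality. If $g$ is monic of exponent $ke_n$, then $g(x)=t^{km}$, and hence $km\geq\gamma(ke_n)$. Lemma~\ref{monic} for $Y=\Af^n$, with $l\to\infty$, gives
$$\gamma(ke_n)\geq\Gamma(ke_n+\one_n)-A(w).$$
The first inequality now follows from the superadditivity of $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lowdegree}]
We may assume that $h$ is nonzero, of degree $e\geq1$. After multiplying $u$ and $w$ by the same integer, we may also assume that both are integer-valued. Choose an arc $x$ such that $\ord_x=u$ on $h$ and on a basis of $R_k$ adapted to $w$. By Proposition~\ref{chain},
\[
u(h)=em+\nu\geq w(h)-\frac ek\big(A(w)-nS(w)\big).\qedhere
\]
\end{proof}

\section{K-stability}

\subsection{Semistability}
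Let $X=\{f=0\}\subseteq\PP^{n-1}$ have degree $d$, with $3\leq d<n$, and assume that $\mexp(X)\geq n/d$. Let $C\subseteq\Af^n$ be its affine cone. By Lemma~\ref{cone}, we have $\mexp(f)\geq n/d>1$. Hence $X$ and $C$ have rational singularities \cite{Sai93}, which are canonical since they are Gorenstein.

Let $v_0$ be a positive multiple of $\ord_E$, with $E$ a dreamy divisor over $X$. For rational $c\geq0$, consider the homogeneous valuation $v=v_0+c\deg$ over $C$, and put
$$\theta(v)=\frac d{d-1}\big((n-1)S(v)-A(v)\big).$$
By (\ref{shift}), we have $\theta(v)=\theta(v_0)+cd$, while $A(v)-(n-d)S(v)$ does not depend on $c$. Forms of degree less than $d$ restrict injectively to $C$. Let $g_1,\ldots,g_r$ be the union of bases of $R_1,\ldots,R_{d-1}$ adapted to $v$; they can be chosen independently of $c$.

\begin{proposition}\label{integral}
If $u$ is a valuation over $\Af^n$ with $u(g_j)\geq v(g_j)$ for all $j$, then $u(f)\geq\theta(v)$.
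\end{proposition}

\begin{proof}
Let $w_s$ be the extension of $v$ from \S\ref{extension}, with $s\gg0$. On $R_{d-1}$ we have $u\geq v\geq w_s$. Theorem~\ref{lowdegree}, (\ref{ws}) and Lemma~\ref{Sws} give
\[
u(f)\geq s-\frac d{d-1}\Big(A(v)+s-(n-1)S(v)-\frac sd\Big)=\theta(v).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(1)]
Since $\deg g_j<d$, we have $0<v(g_j)<\theta(v)$ for $c\gg0$. By Proposition~\ref{integral}, Theorem~\ref{local} applies with $U=\Af^n$, $a_j=v(g_j)$ and $\alpha=n/d$. We obtain
\begin{equation}\label{final}
A(v)\geq\Big(\frac nd-1\Big)\theta(v)=\frac{n-d}{d-1}\big((n-1)S(v)-A(v)\big).
\end{equation}
This is equivalent to $A(v)\geq(n-d)S(v)$, and hence to (\ref{criterion}).
\end{proof}

\subsection{Stability}
We use the theorem of Park \cite{Par25} that a hypersurface of degree $d\geq3$ with $\mexp(X)>n/d$ is GIT stable. By the Hilbert--Mumford criterion, this means the following. If $u$ is a monomial valuation in some linear coordinates, with weights $u_1,\ldots,u_n$ that are not all equal, then
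\begin{equation}\label{git}
u(f)<\frac dn\sum_iu_i.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{main}(2)]
Assume that $\mexp(X)>n/d$, and suppose that equality holds in (\ref{criterion}). We keep the notation above, with $c\gg0$, and write $S=S(v)$. Then
$$A(v)=(n-d)S,\qquad\theta(v)=dS,$$
and equality holds in (\ref{final}). This provides two valuations over $\Af^n$.

First, by the last assertion of Theorem~\ref{local}, applied to an equivariant log-resolution, there is a homogeneous valuation $w'$ such that
$$w'(g_j)\geq v(g_j)\text{ for all }j,\qquad A(w')\leq nS.$$
By Proposition~\ref{integral}, it satisfies $w'(f)\geq dS$.

Second, consider the infimum of $u(f)$ over all valuations $u$ such that $u(g_j)\geq v(g_j)$ for all $j$. It is rational and attained, again by linear programming on a log-resolution. It is at least $dS$ by Proposition~\ref{integral}. It is at most $dS$ by Theorem~\ref{local}, applied with this infimum as $\theta$. Let $u$ be a valuation that attains it.

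After multiplying $v$, $w'$ and $u$ by the same integer, we may assume that they are integer-valued. There is then an arc $x$ such that $\ord_x(g_j)\geq v(g_j)$ for all $j$, and $\ord_x(f)=dS$. Define $x'$, $m$, $\nu$ and the frame as in Proposition~\ref{chain}, for $h=f$. Thus $m=S-\nu/d$.\\

\noindent\emph{Step 1. There are linear forms $\ell_1,\ldots,\ell_{n-1}\in R_1\otimes K$, with $\ell_i$ monic of exponent $e_i$, such that $\sum_i\widetilde v(\ell_i)\geq(n-1)S+\nu/d$.}

Let $w=w_s$ for an integer $s\gg0$, and let $\Gamma$ be its Chebyshev function. We apply Proposition~\ref{chain} with $k=d-1$. By (\ref{ws}) and Lemma~\ref{Sws}, the last term of the chain of inequalities is
$$(n-1)S+\frac sd+\frac{d-1}d(s-\nu)-(n-d)S-s=(d-1)m.$$
Hence equality holds throughout, so $\Gamma(\one_n)=nS(w)$ and $\Gamma(e_n)=(s-\nu)/d$. By Lemma~\ref{jensen}, the function $\Gamma$ is linear, and therefore
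$$\sum_{i<n}\Gamma(e_i)=(n-1)S+\frac\nu d.$$

The form $J=\partial f/\partial z_n$ has degree $d-1$, and $J(x')=d\cdot f(x')\neq0$. Since $\ord_x\geq\widetilde v$ on $R_{d-1}\otimes K$, we have $\widetilde v(J)\leq(d-1)m+\nu$. This gives
$$A(v)+\widetilde v(J)\leq(n-1)S+\frac\nu d=\sum_{i<n}\Gamma(e_i).$$
Fix $i<n$. Let $P$ be a monic form of exponent $l(e_i+e_1+\cdots+e_{n-1})$, with $\widetilde w(P)$ maximal. It does not involve $z_n$, and $\widetilde v(P)\geq\widetilde w(P)$. We apply Lemma~\ref{monic} to $P$, with $Y=C$ and the valuation $v$, and let $l\to\infty$. Since $\widetilde v$ is integer-valued, we obtain a form $\ell_i$, monic of exponent $e_i$, with
$$\widetilde v(\ell_i)\geq\Gamma(e_i)+\sum_{j<n}\Gamma(e_j)-A(v)-\widetilde v(J)\geq\Gamma(e_i).$$
Summing over $i$ proves the claim.\\

\noindent\emph{Step 2. We have $v(g_j)\leq S\deg g_j$ for all $j$.}

Since $w'\geq v$ on $R_1$, we have $\widetilde{w'}(\ell_i)\geq\widetilde v(\ell_i)$. For $a\in\NN^n$, let $q=\lfloor a_n/d\rfloor$. The form
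$$\ell_1^{a_1}\cdots\ell_{n-1}^{a_{n-1}}\,\big(f/f(x')\big)^q\,z_n^{a_n-qd}$$
is monic of exponent $a$, and its value under $\widetilde{w'}$ is at least $\sum_{i<n}a_i\widetilde v(\ell_i)+q(dS-\nu)$. We sum over all $a$ of a given degree, and use (\ref{length}) for $w'$. In the limit we obtain
$$nS(w')\geq\sum_{i<n}\widetilde v(\ell_i)+S-\frac\nu d\geq nS\geq A(w').$$

Let $u'$ be the monomial valuation that agrees with $w'$ on a basis of $R_1$ adapted to $w'$. Clearly $u'\leq w'$, and Theorem~\ref{lowdegree} with $k=1$ gives $u'\geq w'$. Hence $w'$ is monomial in linear coordinates. The sum of its weights is
$$A(w')\leq nS\leq\frac ndw'(f).$$
By (\ref{git}), all the weights are equal, and so they are at most $S$. Therefore $v(g_j)\leq w'(g_j)\leq S\deg g_j$.\\

\noindent\emph{Step 3. Conclusion.}

We now return to $c=0$. By Step 2 and (\ref{shift}), and since $S(v_0)>0$, we have
$$v_0(g_j)\leq(d-1)S(v_0)<dS(v_0)=\theta(v_0).$$
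Choose a linear form $\ell$ with $v_0(\ell)=0$, and let $U=\{\ell\neq0\}\subseteq\Af^n$. Then $v_0$ is a valuation over $C\cap U$. As $U$ does not contain the vertex, $\mexp(f|_U)\geq\mexp(X)$. Choose a real number $\alpha$ with $n/d<\alpha\leq\mexp(X)$.

We apply Theorem~\ref{local} on $U$, to those $g_j$ for which $a_j=v_0(g_j)$ is positive. The conditions given by the other $g_j$ are automatic, so its hypothesis holds by Proposition~\ref{integral}. We obtain
$$A(v_0)\geq(\alpha-1)\,dS(v_0)>(n-d)S(v_0),$$
a contradiction.
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Corollary~\ref{applications}]
At an ordinary singular point of multiplicity $e<d$, the minimal exponent is $(n-1)/e$ \cite[Theorem~E(3)]{MP20}. Since $n>d$, we have
$$\frac{n-1}e\geq\frac{n-1}{d-1}>\frac nd.$$
A simple singularity in $n-1$ variables is the sum of a rational double point and $n-4$ squares. By the Thom--Sebastiani theorem \cite{Sai94}, its minimal exponent is larger than $1+(n-4)/2$, which is at least $n/3$ for $n\geq6$. In both cases $X$ is K-stable by Theorem~\ref{main}. The existence of the metric follows from \cite{LXZ22} and \cite{LTW22}.
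\end{proof}

\begin{example}\label{sharp}
For $3\leq d<n$, let $X$ be defined by
$$f=x_1\cdots x_d+x_{d+1}^d+\cdots+x_n^d.$$
By the Thom--Sebastiani theorem, $\mexp(X)\geq\mexp(f)=1+(n-d)/d=n/d$, so $X$ is K-semistable. It is not K-stable, because its automorphism group contains a torus of dimension $d-1$. Hence $\mexp(X)=n/d$, and the strict inequality in Theorem~\ref{main}(2) cannot be weakened for any $n$ and $d$.
\end{example}

\begin{thebibliography}{dFEM04}

\bibitem[AZ22]{AZ22} H.~Abban and Z.~Zhuang, \emph{K-stability of Fano varieties via admissible flags}, Forum Math. Pi \textbf{10} (2022).

\bibitem[AZ23]{AZ23} H.~Abban and Z.~Zhuang, \emph{Seshadri constants and K-stability of Fano manifolds}, Duke Math. J. \textbf{172} (2023).

\bibitem[Ber72]{Ber72} I.~N.~Bernstein, \emph{The analytic continuation of generalized functions with respect to a parameter}, Funct. Anal. Appl. \textbf{6} (1972).

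\bibitem[BJ20]{BJ20} H.~Blum and M.~Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. \textbf{365} (2020).

\bibitem[dFEM04]{dFEM04} T.~de~Fernex, L.~Ein, and M.~Musta\c{t}\u{a}, \emph{Multiplicities and log canonical threshold}, J. Algebraic Geom. \textbf{13} (2004).

\bibitem[Fuj19a]{Fuj19a} K.~Fujita, \emph{K-stability of Fano manifolds with not small alpha invariants}, J. Inst. Math. Jussieu \textbf{18} (2019).

\bibitem[Fuj19b]{Fuj19b} K.~Fujita, \emph{A valuative criterion for uniform K-stability of $\QQ$-Fano varieties}, J. Reine Angew. Math. \textbf{751} (2019).

\bibitem[KM98]{KM98} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[Laz04]{Laz04} R.~Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.

\bibitem[Li17]{Li17} C.~Li, \emph{K-semistability is equivariant volume minimization}, Duke Math. J. \textbf{166} (2017).

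\bibitem[LTW22]{LTW22} C.~Li, G.~Tian, and F.~Wang, \emph{The uniform version of Yau--Tian--Donaldson conjecture for singular Fano varieties}, Peking Math. J. \textbf{5} (2022).

\bibitem[Liu22]{Liu22} Y.~Liu, \emph{K-stability of cubic fourfolds}, J. Reine Angew. Math. \textbf{786} (2022).

\bibitem[LX19]{LX19} Y.~Liu and C.~Xu, \emph{K-stability of cubic threefolds}, Duke Math. J. \textbf{168} (2019).

\bibitem[LXZ22]{LXZ22} Y.~Liu, C.~Xu, and Z.~Zhuang, \emph{Finite generation for valuations computing stability thresholds and applications to K-stability}, Ann. of Math. (2) \textbf{196} (2022).

\bibitem[LZ21]{LZ21} Y.~Liu and Z.~Zhuang, \emph{Birational superrigidity and K-stability of singular Fano complete intersections}, Int. Math. Res. Not. (2021).

\bibitem[Mus22]{Mus22} M.~Musta\c{t}\u{a}, \emph{Bernstein--Sato polynomials for general ideals vs.\ principal ideals}, Proc. Amer. Math. Soc. \textbf{150} (2022).

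\bibitem[MP20]{MP20} M.~Musta\c{t}\u{a} and M.~Popa, \emph{Hodge ideals for $\QQ$-divisors, $V$-filtration, and minimal exponent}, Forum Math. Sigma \textbf{8} (2020).

\bibitem[OSS16]{OSS16} Y.~Odaka, C.~Spotti, and S.~Sun, \emph{Compact moduli spaces of del Pezzo surfaces and K\"ahler--Einstein metrics}, J. Differential Geom. \textbf{102} (2016).

\bibitem[Par25]{Par25} S.~G.~Park, \emph{The GIT stability and Hodge structures of hypersurfaces via minimal exponent}, arXiv preprint (2025).

\bibitem[PT09]{PT09} S.~T.~Paul and G.~Tian, \emph{CM stability and the generalized Futaki invariant II}, Ast\'erisque \textbf{328} (2009).

\bibitem[Sai93]{Sai93} M.~Saito, \emph{On $b$-function, spectrum and rational singularity}, Math. Ann. \textbf{295} (1993).

\bibitem[Sai94]{Sai94} M.~Saito, \emph{On microlocal $b$-function}, Bull. Soc. Math. France \textbf{122} (1994).

\bibitem[WN14]{WN14} D.~Witt Nystr\"om, \emph{Transforming metrics on a line bundle to the Okounkov body}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{47} (2014).

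\bibitem[Zah75]{Zah75} V.~P.~Zaharjuta, \emph{Transfinite diameter, \v{C}eby\v{s}ev constants, and capacity for compacta in $\CC^n$}, Math. USSR-Sb. \textbf{25} (1975).

\end{thebibliography}

\end{document}
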